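\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{discussion}[theorem]{Discussion}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\CL}{C^k\Lambda^m_\omega}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Traces of Zygmund spaces on arbitrary sets and the finiteness principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
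\maketitle

\begin{abstract}
We characterise the traces of the generalised Zygmund spaces $\CL(\rn)$ on arbitrary sets $E\subset\rn$, for all $k,m,n$ and all majorants $\omega$. A function on $E$ is a trace if, and only if, its restrictions to the subsets with at most $N(k,m,n)$ points have uniformly bounded extensions. This solves the finiteness problem of Brudnyi and Shvartsman for the whole scale. It contains the finiteness principles of Fefferman ($m=1$) and Shvartsman ($k=0$, $m=2$), and appears to be new already for $B^2_{\infty,\infty}(\R^2)$. Local solutions are glued by cut-off functions spread over many scales, a device taken from the density results in \cite{CH}.
\end{abstract}

\section{Introduction}

This paper deals with traces on sets about which nothing is assumed. Given a normed space $X$ of continuous functions on $\rn$, a set $E\subset\rn$ and $f:E\to\R$, one wants to estimate
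\[
\|f\,|\,X(E)\|=\inf\{\|F\,|\,X\|:\ F|_E=f\}
\]
in terms of $f$ alone. The question goes back to Whitney \cite{Wh}. For Besov spaces it has satisfactory answers when $E$ carries a suitable measure or preserves Markov's inequality, see \cite{JW}, and \cite{Ch} for recent work on thick sets. A general set, however, may lie close to different algebraic varieties at different places and scales. Then $f$ does not determine the polynomials which approximate its extension locally. Brudnyi and Shvartsman proposed to replace explicit formulas by the \emph{finiteness principle}: there are $N$ and $C$, independent of $E$ and $f$, such that
\begin{equation}\label{FP}
\|f\,|\,X(E)\|\le C\sup\{\|f\,|\,X(S)\|:\ S\subset E,\ \#S\le N\}.
\end{equation}
Their problem is whether \eqref{FP} holds in the spaces $\CL(\rn)$ of functions whose $k$-th derivatives have $m$-th differences bounded by a majorant $\omega$; we refer to \cite{BS1,Sh2,BB}.

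For $n=1$ the traces were described by Jonsson and Shevchuk \cite{Jo,She}. In higher dimensions Shvartsman \cite{Sh1} proved \eqref{FP} for $k=0$, $m=2$, with the sharp number $N=3\cdot2^{n-1}$. The case $k=m=1$ is due to Brudnyi and Shvartsman \cite{BS4}, and Fefferman \cite{Fe1,Fe2} settled $m=1$ for every $k$. For $m=2$ and $k\ge1$ there is a finiteness theorem when the full $k$-jet, and not only the function, is prescribed on $E$, see \cite{BS3}. The general problem was recast in \cite{Sh2} as a Lipschitz selection problem. As far as we know it has remained open even for the H\"older--Zygmund spaces $B^s_{\infty,\infty}(\rn)$ with $s=2,3,\dots$ and $n\geq 2$.

The difficulty is as follows. If $m=1$, the approximating polynomials converge when a cube shrinks to a point, and local extensions can be glued by a Whitney partition of unity. If $m\ge2$, their coefficients of degree $i>k$ may drift by $t^{k-i}\omega(t)$ at each dyadic scale $t$. Two local extensions then differ by an amount accumulated over many scales, and one cannot pass from one to the other within a single scale. For $m\ge3$ even the degree in which this drift is critical may change infinitely often.

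We use the main idea of Caetano and Haroske \cite[Sect.~3.2]{CH}. To prove that test functions vanishing near an $h$-set are dense in a Besov space of generalised smoothness, they replace one cut-off function by a convex combination of cut-off functions of many consecutive scales, with weights $\sigma_j^{-q'}/\sum_l\sigma_l^{-q'}$. We need the version with $q'=1$ and $\sigma_j^{-1}=2^{-j(k-i)}\omega(2^{-j})$. For instance, in the Zygmund class it costs $\sim1$ to cut off the function $x_1$ near the origin at one scale, but only $\sim1/j$ to do so over $j$ scales. Building partitions of unity from such functions we arrive at Theorem~\ref{main}:
\begin{center}
\emph{\eqref{FP} holds for $X=\CL(\rn)$, with $N$ and $C$ depending only on $k,m,n$.}
\end{center}
No regularity of $\omega$ is required. The extension can also be chosen linear in $f$.

Several other ideas are borrowed. The use of Helly's theorem, and the induction on the directions in which the data leave freedom, are Fefferman's \cite{Fe1,Fe2}, see also \cite{FIL}. Translation and dilation invariant spaces of polynomials serve as labels in \cite{CFIK}. Coverings adapted to a length scale in a non-doubling metric follow \cite{FS}, and the discretisation of $\omega$ is that of \cite{Os,Ja}. What we add is an induction on the degree, and cut-off and division operations which are valid across arbitrarily many scales. None of the finiteness theorems quoted above is used.

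Section~\ref{s2} contains the necessary facts about majorants and translates the problem into one about families of polynomials. In Section~\ref{s3} we develop the two operations, combine them in Proposition~\ref{select}, and deduce Theorem~\ref{main} and its corollaries.

\section{Preliminaries}\label{s2}

\subsection{General notation}

All functions are real-valued. We fix integers $k\ge0$ and $m,n\ge1$ and put $M=k+m$. Constants depending only on $k,m,n$ are called \emph{absolute}. In this section $\lesssim$ and $\sim$ refer to absolute constants. Let $\PP$ be the space of polynomials on $\rn$ of degree less than $M$, and $D=\dim\PP$. We write $|\nabla^cu|=\max_{|\alpha|=c}|\partial^\alpha u|$.

A \emph{level} is a number $2^{-j}$, $j\in\N_0$, and intervals such as $[t,t']$ consist of levels only. A \emph{cube} $Q$ is a closed cube parallel to the axes, with arbitrary centre $x_Q$, whose side length $t_Q$ is a level. The Taylor polynomial of $u$ at $x_Q$ of order $M-1$ is $T_Qu$, and
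\[
|u|_{Q,d}=\max_{d\le c\le M}t_Q^c\sup_Q|\nabla^cu|,\qquad |u|_Q=|u|_{Q,0}.
\]

\subsection{Majorants}

\begin{definition}
A \emph{majorant} is a non-decreasing function $\omega$ on $\{0<t\le1\}$ with $\omega(1)=1$ and $\omega(0+)=0$ such that $\omega(t)/t^m$ is non-increasing. We put
\[
\rho_c(t)=t^{k-c}\omega(t),\qquad c\in\R .
\]
\end{definition}

Let $u_0=1$, and let $u_{l+1}$ be the largest level below $u_l$ with
\[
\rho_k(u_{l+1})\le\tfrac12\rho_k(u_l)\quad\text{and}\quad\rho_M(u_{l+1})\ge2\rho_M(u_l).
\]
The sequence stops if there is no such level. Let $J$ be the set of all $u_l$. For levels $t\le t'$ put
\[
V_c(t,t')=V_c(t',t)=\max_{u\in[t,t']}\rho_c(u)+\sum_{u\in J\cap[t,t']}\rho_c(u).
\]
This will measure the possible drift of derivatives of order $c$ between the two levels.

\begin{lemma}\label{weights}
Let $b,c,d$ be non-negative integers and $t\le t'$. In {\upshape(i)}, {\upshape(iii)} and {\upshape(iv)} let $c\le2M$.
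\begin{itemize}
\item[\upshape(i)] $V_c$ increases with the interval and satisfies the triangle inequality, and $V_c(t,2t')\lesssim V_c(t,t')$.
\item[\upshape(ii)] With $V_c=V_c(t,t')$,
\begin{equation}\label{V}
t^bV_{c+b}\le V_c\le t'^bV_{c+b},\qquad \frac{V_{d+b}}{V_d}\le\frac{V_{c+b}}{V_c}\quad\text{if } d\le c.
\end{equation}
\item[\upshape(iii)] $V_c(t,t')\lesssim\rho_c(t')$ if $c\le k$, and $V_c(t,t')\lesssim\rho_c(t)$ if $c\ge M$.
\item[\upshape(iv)] $V_c(t,t')\lesssim\rho_c(t)+\rho_c(t')+\sum_{u\in J\cap(t,t')}\rho_c(u)$. If $k<c<M$, then $\sum_{u\in[t,t']}\rho_c(u)\lesssim V_c(t,t')$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the definition and $\rho_c(2u)\sim\rho_c(u)$. For (ii) note that $\rho_c(u)=u^b\rho_{c+b}(u)$, and that maxima and sums of log-convex functions of $c$ are log-convex. Part (iii) holds because $\rho_k$ and $\rho_M$ are monotone and vary at least geometrically along $J$. By the maximality of $u_{l+1}$, one of these two functions is constant on $[u_{l+1},u_l]$ up to an absolute factor. If the sequence stops, the same is true of $\rho_M$ below its last term. On each of these intervals $\rho_c(u)$ is therefore equivalent to a multiple of $u^{k-c}$ or of $u^{M-c}$, which gives (iv).
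\end{proof}

\begin{definition}
For $0\le i\le M$ and a level $t$, let $S_i(t)$ be the set of levels $s\ge t$ such that $\rho_{i-1/2}(s)\ge\rho_{i-1/2}(u)$ for all $u\in[t,s]$.
\end{definition}

\begin{lemma}\label{records}
Let $0\le i<M$.
\begin{itemize}
\item[\upshape(i)] If $s\in S_{i+1}(t)$, then $s\in S_i(t)$, $\rho_i(t)\le(t/s)^{1/2}\rho_i(s)$ and $V_i(t,s)\le5\rho_i(s)$.
\item[\upshape(ii)] If $t\le t'\le s$ and $S_i(t)\cap(t',s)=\emptyset$, then $V_i(t,s)\lesssim V_i(t,t')$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) we have $\rho_i(u)\le(u/s)^{1/2}\rho_i(s)$ on $[t,s]$, which implies all three claims. In (ii), if $u\in(t',s)$, a maximum point of $\rho_{i-1/2}$ on $[t,u]$ belongs to $S_i(t)$ and hence to $[t,t']$. Thus $\rho_i(u)\le(t'/u)^{1/2}V_i(t,t')$. Now sum over $u$ and use Lemma~\ref{weights}(i) for the last level.
\end{proof}

\subsection{Function spaces of Zygmund type}

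\begin{definition}
Let $\omega$ be a majorant. Then $\CL(\rn)$ consists of all $F\in C^k(\rn)$ with
\[
\|F\,|\,\CL\|=\max_{c\le k}\|\nabla^cF\|_\infty+\max_{|\alpha|=k}\ \sup_{0<|\xi|\le1}\frac{\|\Delta^m_\xi\partial^\alpha F\|_\infty}{\omega(|\xi|)}<\infty ,
\]
where $\Delta^m_\xi$ is the $m$-th difference with step $\xi$.
\end{definition}

\begin{example}\label{ex}
For $m=1$ one obtains $C^{k,\omega}(\rn)$. For $m=2$ and $\omega(t)=t$ one obtains $B^{k+1}_{\infty,\infty}(\rn)$ with an equivalent norm, see \cite{Tr}.
\end{example}

\begin{definition}
A \emph{field} on a set $Z$ of cubes is a family $F=(F_Q)_{Q\in Z}$ in $\PP$. We denote by $\|F\|$ the least $C$ such that
\[
\sup_{Q'}|\nabla^c(F_Q-F_{Q'})|\le C\,V_c(t_{Q'},t_Q)
\]
for all $c$ and all $Q'\subset Q$ in $Z$. The field \emph{interpolates} $f:E\to\R$ if $F_Q(x_Q)=f(x_Q)$ whenever $x_Q\in E$.
\end{definition}

\begin{remark}\label{perturb}
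If each $F_Q$ is changed by a polynomial $P$ with $|P|_Q\le\rho_0(t_Q)$, then $\|F\|$ changes by at most $2$. Moreover, by \eqref{V},
\begin{equation}\label{down}
t_{Q'}^{-d}|F_{Q'}|_{Q',d}\le t_Q^{-d}|F_Q|_{Q,d}+\|F\|\,V_d(t_{Q'},t_Q),\qquad Q'\subset Q .
\end{equation}
\end{remark}

We need the Whitney--Brudnyi inequality \cite{Br}: for $u\in C(Q)$ and $l\in\N$ there is a polynomial $P$ of degree less than $l$ with
\[
\sup_Q|u-P|\le C(l,n)\sup\{|\Delta^l_\xi u(x)|:\ x,\,x+l\xi\in Q\}.
\]

\begin{proposition}\label{dictionary}
{\upshape(i)} If $\|F\,|\,\CL\|\le1$, there is a field $(F_Q)$ on the set of all cubes with norm $\lesssim1$ such that $F_Q(x_Q)=F(x_Q)$, and $|F_Q|_Q\lesssim1$ when $t_Q=1$.

{\upshape(ii)} Let $Q_0$ be a unit cube, $\chi\in C^\infty(\rn)$ supported in $\frac12Q_0$ with $|\chi|_{Q_0}\lesssim1$, and $t_1$ a sufficiently small level. Let $(F_Q)$ be a field of norm at most $1$ on all $Q\subset Q_0$ with $t_Q\ge t_1$, and let $|F_{Q_0}|_{Q_0}\le1$. Then there is a smooth $u$ with $\supp u\subset\supp\chi$, $\|u\,|\,\CL\|\lesssim1$ and
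\[
|u(x_Q)-\chi(x_Q)F_Q(x_Q)|\lesssim\omega(t_1)\qquad\text{if } t_Q=t_1 .
\]
The derivatives of $u$ of order $k$ have a modulus of continuity independent of $t_1$.
\end{proposition}

\begin{proof}
(i) Let $t=t_Q$. Since $|\Delta^M_\xi F|\lesssim|\xi|^k\omega(|\xi|)$, there is $F_Q\in\PP$ such that $v=F-F_Q$ satisfies $|v|\lesssim\rho_0(t)$ on $Q$. Adding a constant we may assume $v(x_Q)=0$. For $|\alpha|=k$ there is also a polynomial $p$ of degree less than $m$ with $|\partial^\alpha v-p|\lesssim\omega(t)$ on $Q$. Testing with $p$ times a bump function adapted to $Q$ and integrating by parts gives $\sup_Q|p|\lesssim\omega(t)$. By the interpolation inequality for intermediate derivatives, $|\nabla^cv|\lesssim\rho_c(t)$ on $Q$ for $c\le k$. This yields the required bound for $F_Q-F_{Q'}$ when $c\le k$. For $c>k$ join $Q'$ to $Q$ by an increasing chain with one cube of each level, apply Markov's inequality to consecutive differences, and use Lemma~\ref{weights}(iv). Markov's inequality also gives the bound for unit cubes.

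(ii) Let $g=\sum\chi_QF_Q$, where $(\chi_Q)$ is a standard smooth partition of unity on $\frac34Q_0$ subordinate to a lattice of cubes of side $t_1$, and let $u=\chi g$. Two intersecting cubes of side $t_1$ lie in one of side $2t_1$. Hence $|g-F_{Q'}|_{Q'}\lesssim\rho_0(t_1)$ for every cube $Q'$ of side $t_1$ which meets $\supp\chi$. If $Q\subset Q_0$ has side $t\ge t_1$, Lemma~\ref{weights} now gives, on $Q\cap\supp\chi$,
\[
|\nabla^c(g-F_Q)|\lesssim\omega(t)\quad(c\le k),\qquad|\nabla^cF_Q|\le1+V_c(t,1)\lesssim\rho_M(t)\quad(c\le M).
\]
Also $|\nabla^cu|\lesssim\rho_M(t_1)$ for $c\le M$, and $|\nabla^cu|\lesssim1$ for $c\le k$. Thus, on any cube of side $t\le\frac14$, the function $u$ is the sum of one with $k$-th derivatives $\lesssim\omega(t)$ and one with derivatives up to order $M$ that are $\lesssim\omega(t)/t^m$. All assertions follow.
\end{proof}

\begin{lemma}\label{fixed}
Let $F$ be a field on a set of subcubes of $R$ which includes $R$, and let $g\in C^M(R)$. If $\|F\|\le1$, $|g|_R\le1$ and $\sup_R|\nabla^M(gF_R)|\le\rho_M(t_R)$, then the field $(T_Q(gF_Q))_Q$ has norm $\lesssim1$.
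\end{lemma}

\begin{proof}
By Leibniz's rule and \eqref{V}, $|\nabla^c(g(F_Q-F_{Q'}))|\lesssim V_c(t_{Q'},t_Q)$ on $Q'\subset Q$ for $c\le M$. For the pair $Q\subset R$ and $c=M$ this shows that $|\nabla^M(gF_Q)|\lesssim\rho_M(t_Q)$ on $Q$. Hence $|gF_Q-T_Q(gF_Q)|_Q\lesssim\rho_0(t_Q)$, and the claim follows.
\end{proof}

The next lemma organises finitely many cubes into a tree.

\begin{lemma}\label{tree}
Let $Z$ consist of at most $N$ subcubes of $R$. There are $\beta=\beta(N)$ and, for $Q\in Z$ and $u\in[t_Q,t_R]$, cubes $Q[u]$ of side $\min\{\beta u,t_R\}$ such that $Q\subset Q[u]\subset R$, $Q[u]$ increases with $u$, and
\[
Q'[u]=Q[u]\qquad\text{if } Q'\subset Q\text{ and } u\ge t_Q .
\]
\end{lemma}

\begin{proof}
Let $\beta\ge4N$ be a power of $2$. The components of the union of all $Q\in Z$ with $t_Q\le u$ have diameter at most $Nu$ in the maximum norm. Choose a point in each, and assign to $Q$ the cube of side $\beta u$ centred at the point of its component. These cubes contain $Q$ and increase with $u$. Replace such a cube by $R$ if $\beta u\ge t_R$, and otherwise translate it into $R$ by the shortest possible vector. Looking at each coordinate separately one sees that inclusions are preserved.
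\end{proof}

\section{Traces on $E$}\label{s3}

The set $E\subset\rn$ is now fixed. No constant will depend on $E$ or $\omega$.

\subsection{Systems and division}

\begin{definition}
Let $R$ be a cube, $f:E\to\R$ and $P\in\PP$. A \emph{solution} of the \emph{system} $\Sigma_R(f,P)$ on a finite set $Z$ of subcubes of $R$ is a field $F$ on $Z\cup\{R\}$ which interpolates $f$ and has $F_R=P$. We also admit systems with further conditions, each of which confines one $F_Q$ to an affine subspace of $\PP$.

A system is \emph{$(N,C)$-solvable} if it has a solution of norm at most $C$ on every $Z$ with $\#Z\le N$. A solution on $Z$ is \emph{$N$-extendable} (with constant $C$) if, whenever $\#Z'\le N$, it is the restriction of a solution on $Z\cup Z'$ of norm at most $C$. Finally,
\[
\sigma_N(R)=\{q\in\PP:\ \Sigma_R(0,q)\text{ is }(N,1)\text{-solvable}\}.
\]
\end{definition}

The sets $\sigma_N(R)$ are convex and symmetric, and decrease with $N$. If two $N$-extendable solutions of systems with the same $f$ are both defined at $Q$, then their difference at $Q$ belongs to $2C\sigma_N(Q)$.

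\begin{lemma}\label{helly}
If a system is $(N',C)$-solvable and $N'\ge\#Z+(D\#Z+1)N$, then it has an $N$-extendable solution on $Z$ with constant $C$.
\end{lemma}

\begin{proof}
For each $Z'$ with $\#Z'\le N$, the restrictions to $Z$ of the solutions on $Z\cup Z'$ of norm at most $C$ form a compact convex subset of $\PP^Z$. Any $D\#Z+1$ of these sets intersect, so Helly's theorem applies.
\end{proof}

\begin{definition}
A \emph{label} is a possibly empty sequence $h=(h_1,\dots,h_\kappa)$ of non-zero homogeneous polynomials $h_\nu\in K_{\nu-1}$, where
\[
K_0=\PP,\qquad K_\nu=\{P\in K_{\nu-1}:\ h_\nu(\partial)P=0\}.
\]
We write $d_\nu=\deg h_\nu$, $K=K_\kappa$ and $\GG=\{(h_\nu(\partial)P)_{\nu=1}^\kappa:\ P\in\PP\}$.
\end{definition}

Since $h_\nu\notin K_\nu$, we have $\kappa\le D$. The spaces $K_\nu$ and $\GG$ are translation invariant and graded, where a homogeneous $\nu$-th component of degree $b$ in $\GG$ is given the degree $b+d_\nu$. For the scalar product $(P,P')\mapsto(P(\partial)P')(0)$, multiplication by $h_\nu$ is adjoint to $h_\nu(\partial)$. Therefore
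\begin{equation}\label{fischer}
g\mapsto\sum_\nu g_\nu h_\nu\quad\text{induces a graded isomorphism}\quad\GG\to\PP/K .
\end{equation}

From now on $Q_0$ is a cube of side $t_0$, and $\TT$ is a family of subcubes of $Q_0$ with sides in $[t_1,t_0]$. We consider polynomials $q_\nu$ and numbers $\lambda_\nu>0$ with
\begin{equation}\label{lead}
|q_\nu-\lambda_\nu h_\nu|_{Q_0,d_\nu}\le\eps\lambda_\nu t_0^{d_\nu},\qquad V_{d_\nu}(t_1,t_0)\le\eps\lambda_\nu .
\end{equation}
For $g\in\GG$ and fields $y_1,\dots,y_\kappa$ we abbreviate $g\cdot y_Q=\sum_\nu\lambda_\nu^{-1}g_\nu y_{\nu,Q}$.

\begin{proposition}\label{division}
Given $h$, $N$ and $\Lambda\ge1$, there are $\eps,C>0$ with the following property. Every set $Z$ of at most $N$ subcubes of $Q_0$ is contained in a set $Z'$ of at most $3N$ subcubes for which the following holds. Let $y_\nu$ be solutions of $\Sigma_{Q_0}(0,q_\nu)$ on $Z'$ with \eqref{lead}, $\|y_\nu\|\le\Lambda$ and
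\begin{equation}\label{low}
|y_{\nu,Q}|_Q\le\Lambda\lambda_\nu t_Q^{d_\nu},\qquad Q\in Z'\cap\TT .
\end{equation}
Then for $Q\in Z\cap\TT$ the space $I_Q=\{T_Q(g\cdot y_Q):g\in\GG\}$ is a complement of $K$ in $\PP$. For every solution $F$ of $\Sigma_{Q_0}(f,P_0)$ on $Z'$ there is a solution $\tilde F$ on $Z$ with $\|\tilde F\|\le C\|F\|$ and
\begin{equation}\label{proj}
\tilde F_Q\in(P_0+K)\cap(F_Q+I_Q),\qquad Q\in Z\cap\TT .
\end{equation}
\end{proposition}

\begin{proof}
Here constants may depend on $h,N,\Lambda$. We may assume $\TT\ne\emptyset$, $P_0=0$ and $\|F\|\le1$. Apply Lemma~\ref{tree} in $Q_0$. For $Q\in Z$ let $R(Q)$ be the smallest of the cubes $Q[u]$ which contains a cube of $\TT$, and let $R(Q_0)=Q_0$. We obtain $Z'$ by adding, for each $Q\in Z$, the cube $R(Q)$ and one cube of $\TT$ inside it.

\emph{Step 1.} Let $R\in Z'$ contain some $Q\in Z'\cap\TT$, let $s\in[t_R,t_0]$, and write $V_c=V_c(t_R,s)$. We drop the index $\nu$ for a moment. By \eqref{lead} and \eqref{V} we have on $R$, for $b\ge0$ and $c\ge d$,
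\begin{align*}
|\nabla^{d+b}(y_R-\lambda h)|&\le\eps\lambda t_0^{-b}+\Lambda V_{d+b}(s,t_0)+\Lambda V_{d+b}\\
&\lesssim\eps\lambda\big(s^{-b}+V_{d+b}/V_d\big)\lesssim\eps\lambda\,V_{c+b}/V_c .
\end{align*}
In particular, $|y_R|_{R,d}\lesssim\lambda t_R^d$. For $e<d$, \eqref{low} gives
\[
|\nabla^ey_R|\lesssim\lambda t_Q^{d-e}+V_e(t_Q,t_R)\lesssim\lambda t_R^{d-e}\qquad\text{on } Q.
\]
By Taylor's formula $|y_R|_R\lesssim\lambda t_R^d$, and so
\[
|\nabla^{d-b}y_R|\lesssim\lambda\,V_{c-b}/V_c\qquad\text{on } R,\quad 0\le b\le d\le c .
\]
For polynomials $P$ of any degree and $g\in\GG$ put
\[
[P]=\max_c\frac{|\nabla^cP(x_R)|}{V_c},\qquad[g]=\max_{\nu,b}\frac{|\nabla^bg_\nu(x_R)|}{V_{d_\nu+b}} .
\]
Expand around $x_R$. In these norms the map $g\mapsto T_R(g\cdot y_R)$ from $\GG$ to $\PP/K$ is a sum of three maps: the isomorphism \eqref{fischer}, a map of norm $\lesssim1$ which strictly lowers the degree, and a map of norm $\lesssim\eps$. The sum of the first two is triangular and has an inverse of norm $\lesssim1$. For small $\eps$ the whole map is thus invertible, and
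\begin{equation}\label{inverse}
\max_\nu[\lambda_\nu^{-1}g_\nu y_{\nu,R}]\lesssim[g]\lesssim\inf_{P\in K}[T_R(g\cdot y_R)-P].
\end{equation}
This proves the assertion about $I_Q$. By \eqref{V}, the values at $x_R$ in these norms can be replaced by suprema over $R$.

\emph{Step 2.} Define $g^R\in\GG$ by $F_R-T_R(g^R\cdot y_R)\in K$, with $g^{Q_0}=0$. For $s=t_0$ we have $[F_R]\le1$, hence $[g^R]\lesssim1$. It follows that $|\lambda_\nu^{-1}g^R_\nu|_R\lesssim\eps$, and that
\[
\sup_R|\nabla^M(\lambda_\nu^{-1}g^R_\nu y_{\nu,R})|\lesssim V_M(t_R,t_0)\lesssim\rho_M(t_R).
\]
By Lemma~\ref{fixed} the field $F^R_Q=F_Q-T_Q(g^R\cdot y_Q)$, $Q\subset R$, has norm $\lesssim1$. It interpolates $f$. Let $R'\subset R$ be another cube as in Step 1, and use the norms belonging to $R'$ and $s=t_R$. Since $[F^R_{R'}-F^R_R]\lesssim1$ and both $F^R_R$ and $F^{R'}_{R'}$ lie in $K$, \eqref{inverse} applied to $g^R-g^{R'}$ yields
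\begin{equation}\label{edge}
\sup_{R'}|\nabla^c(F^{R'}_{R'}-F^R_R)|\lesssim V_c(t_{R'},t_R).
\end{equation}

Put $\tilde F_Q=F^{R(Q)}_Q$ and let $Q'\subset Q$. If $R(Q')=R(Q)$, the required bound for $\tilde F_Q-\tilde F_{Q'}$ is already known. Otherwise $R(Q')\subset R(Q)$ and $t_{R(Q)}\le\beta t_Q$. The bound then follows by going from $Q'$ to $R(Q')$, from there to $R(Q)$ by \eqref{edge}, and finally to $Q$.

If $Q\in Z\cap\TT$, then again $t_{R(Q)}\le\beta t_Q$, so the $|\cdot|_Q$-distance from $\tilde F_Q$ to $K$ is $\lesssim\rho_0(t_Q)$. By \eqref{inverse} with $R=Q$ and $s=t_Q$, we reach $K$ by subtracting an element of $I_Q$ of this size. Remark~\ref{perturb} completes the proof.
\end{proof}

The hypotheses of our induction involve a label $h$, an integer $0\le i\le M$ and parameters $N,N^*,\Lambda,\eps$. Put $d_{\kappa+1}=i$.
\begin{itemize}
\item[(A1)] For $1\le\nu\le\kappa$ there are $q_\nu\in K_{\nu-1}\cap\sigma_{N^*}(Q_0)$ and $\lambda_\nu>0$ with \eqref{lead}.
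\item[(A2)] For $1\le\nu\le\kappa+1$, $Q\in\TT$ and $q\in K_{\nu-1}\cap\sigma_N(Q)$,
\[
|q|_Q\le\Lambda\big(|q|_{Q,d_\nu}+\rho_0(t_Q)\big).
\]
\end{itemize}
The first says that the data leave much freedom in the directions $h_\nu$. The case $\nu=\kappa+1$ of the second says that, once these directions are fixed, derivatives of order below $i$ are controlled on $\TT$ by the remaining ones.

\begin{lemma}\label{flat}
Given $N\le N'$, there is $N^*$ such that for every $h$ and $\Lambda$ the following holds under {\upshape(A1)} and {\upshape(A2)}, for all sufficiently small $\eps$ and with $C$ independent of $\eps$.
\begin{itemize}
\item[\upshape(i)] For $R\in\TT$, condition {\upshape(A1)} holds with $R$, $N'$, $C\eps$ in place of $Q_0$, $N^*$, $\eps$.
\item[\upshape(ii)] Let $R\in\TT\cup\{Q_0\}$ and $N''\le N'$. Suppose that $\Sigma_R(f,P)$, possibly with values in $P+K$ prescribed at some cubes of $\TT$, is $(3N'',1)$-solvable. Then it is $(N'',C)$-solvable after adding the conditions $F_Q\in P+K$ for all $Q\in\TT$, $Q\subset R$.
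\end{itemize}
\end{lemma}

\begin{proof}
We claim that for any $L\ge N$, if $N^*$ is large enough, $\Sigma_{Q_0}(0,q_\nu)$ has on each set of at most $L$ cubes an $L$-extendable solution $y_\nu$ whose values on $\TT$ lie in $K_{\nu-1}$, with a constant depending on $h,L,\Lambda$. For such a solution \eqref{down}, \eqref{lead} and (A2) give
\begin{equation}\label{section}
|y_{\nu,Q}-\lambda_\nu h_\nu|_{Q,d_\nu}\le C\eps\lambda_\nu t_Q^{d_\nu},\qquad|y_{\nu,Q}|_Q\le C\lambda_\nu t_Q^{d_\nu},\qquad Q\in\TT .
\end{equation}
For $\nu=1$ the claim is Lemma~\ref{helly}. Suppose it holds for all smaller indices with a much larger $L$. By Proposition~\ref{division} for the label $(h_1,\dots,h_{\nu-1})$, the system stays solvable when its values on $\TT$ are confined to $q_\nu+K_{\nu-1}=K_{\nu-1}$. Lemma~\ref{helly} then proves the claim for $\nu$. There are at most $D$ steps, so $N^*$ does not depend on $h$ or $\Lambda$.

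Take $L=3N'+1$. In (i) use $y_{\nu,R}/C$ and $\lambda_\nu/C$. For (ii) apply Proposition~\ref{division} in the cube $R$. By \eqref{proj}, values on $\TT$ which already lie in $P+K$ are not changed.
\end{proof}

\subsection{Cut-off functions spread over many levels}

\begin{discussion}
Suppose that the $i$-th derivatives of two solutions differ by about $a$. Following \cite{CH}, we pass from one to the other gradually, giving the level $u$ a share of about $\rho_i(u)/a$. In other words, we multiply their difference by a function $\zeta$ of the level with Lipschitz constant $1/a$ with respect to $V_i$. But the lower derivatives of the difference are controlled only on $\TT$. Along each branch of the tree from Lemma~\ref{tree} we therefore postpone every change of $\zeta$ until the branch next comes close to $\TT$. The following condition makes this harmless.
\end{discussion}

\begin{definition}
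The family $\TT$ is \emph{$i$-closed} if $Q\in\TT$, $Q\subset R\subset Q_0$ and $t_R\in S_i(t_Q)$ imply $R\in\TT$.
\end{definition}

\begin{proposition}\label{cutoff}
Let $0\le i<M$, let $\TT$ be $i$-closed, $R\in\TT$, $a>0$, and let $t^-\le t_R$ be a level with $V_i(t^-,t_R)\le\gamma a$. Let $\zeta:[t_1,t_0]\to\R$ vanish outside $[t^-,t_R)$ and satisfy
\[
0\le\zeta\le1,\qquad|\zeta(t)-\zeta(t')|\le V_i(t,t')/a .
\]
Let $\psi$ be smooth with $|\psi|_R\le\gamma$, and suppose that every subcube of $Q_0$ of side at most $t_R/4$ which meets $\supp\psi$ lies in $R$.

Then for every finite set $Z$ of subcubes of $Q_0$ there is $Z'\supset Z\cup\{R\}$ with $\#Z'\le3\#Z+1$ and the following property. Let $G$ be a field on $\{Q\in Z':Q\subset R\}$ which interpolates $0$, with $\|G\|\le1$ and
\begin{equation}\label{size}
|G_Q|_Q\le t_Q^i\big(a+V_i(t_Q,t_R)\big)\qquad\text{if } Q\in\TT .
\end{equation}
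Then $\Sigma_{Q_0}(0,0)$ has a solution $\tilde G$ on $Z$ with $\|\tilde G\|\le C(\gamma,\#Z)$ such that, for $Q\in Z\cap\TT$, we have $\tilde G_Q=\zeta(t_Q)T_Q(\psi G_Q)$ if $Q\subset R$, and $\tilde G_Q=0$ otherwise.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{tree} to $R$ and the cubes of $Z$ inside $R$. Call a level $u\in[t_Q,t_R]$ \emph{marked} for $Q$ if $Q[u]$ contains a cube of $\TT$ of side $u$. The level $t_R$ is always marked. If $u$ is marked, so is every element of $S_i(u)$ up to $t_R$, since $\TT$ is $i$-closed. Let $s(Q)$ be the least marked level; it equals $t_Q$ for $Q\in\TT$. We form $Z'$ by adding $R$, the cubes $Q[s(Q)]$, and in each of these a cube of $\TT$ of side $s(Q)$.

We show that the field $H_Q=\zeta(s(Q))G_Q$ has bounded norm. Let $Q'\subset Q$ have sides $t'\le t$, and put $s'=s(Q')$, $s=s(Q)$ and $\delta=|\zeta(s')-\zeta(s)|$. It suffices to prove that
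\begin{equation}\label{want}
\delta\,|\nabla^cG_{Q'}|\lesssim V_c(t',t)\qquad\text{on } Q'.
\end{equation}
Assume $\delta\ne0$. Then $s'<t\le s$, because otherwise $s'=s$, and also $s\ge t^-$. No level in $[t,s)$ is marked, so $V_i(s',s)\lesssim V_i(s',t)$ by Lemma~\ref{records}(ii). Put $B=a+V_i(s',t_R)$. Then $B\lesssim a+V_i(s',s)$ and $\delta\le\min\{1,V_i(s',s)/a\}$. Consequently
\begin{equation}\label{dB}
\delta B\lesssim V_i(s',t).
\end{equation}
By \eqref{size} for the cube of $\TT$ added in $Q'[s']$, we have $|G_{Q'[s']}|_{Q'[s']}\lesssim s'^iB$. Hence, for $c<i$,
\[
|\nabla^cG_{Q'}|\lesssim s'^{\,i-c}B+V_c(t',t)\qquad\text{on } Q'.
\]
For $c\ge i$ we use instead \eqref{size} at $R$ and \eqref{down}, and obtain
\[
|\nabla^cG_{Q'}|\le|\nabla^cG_Q|+V_c(t',t)\lesssim t^{i-c}B+V_c(t',t)\qquad\text{on } Q'.
\]
In both cases \eqref{want} follows from \eqref{dB} and \eqref{V}.

Since $H_R=0$, Lemma~\ref{fixed} shows that $\tilde G_Q=T_Q(\psi H_Q)$ has bounded norm. Put $\tilde G_Q=0$ for $Q\not\subset R$. If $Q'\subset Q$, $Q\not\subset R$ and $\tilde G_{Q'}\ne0$, then $t_Q>t_R/4$. As $\tilde G_R=0$, we get $|\nabla^c\tilde G_{Q'}|\lesssim V_c(t_{Q'},t_R)\lesssim V_c(t_{Q'},t_Q)$ on $Q'$.
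\end{proof}

\subsection{Selection of polynomials}

\begin{proposition}\label{select}
For $\theta\in\N_0$ and $N\in\N$ there is $N^*=N^*(\theta,N)$ with the following property. For every label $h$ and $0\le i\le M$ with $\dim K+M-i\le\theta$, and every $\Lambda\ge1$, there are $\eps,C>0$ such that the next statement holds.

Assume {\upshape(A1)} and {\upshape(A2)}, let $\TT$ be $i$-closed, and let $\Sigma_{Q_0}(f,P_0)$ be $(N^*,1)$-solvable. Then there are $P_Q\in P_0+K$, $Q\in\TT$, such that this system with the further conditions $F_Q=P_Q$, $Q\in\TT$, is $(N,C)$-solvable.
\end{proposition}

\begin{proof}
Suppose first that $i=M$. By Lemma~\ref{flat} we may add the conditions $F_Q\in P_0+K$, $Q\in\TT$. Let $P_Q$ be the value of an $N$-extendable solution on $\{Q\}$. If $\#Z\le N$ and $F$ is an $N$-extendable solution on $Z$, then $F_Q-P_Q\in K\cap C\sigma_N(Q)$ for $Q\in Z\cap\TT$. Since $|\cdot|_{Q,M}$ vanishes on $\PP$, (A2) gives $|F_Q-P_Q|_Q\le C\Lambda\rho_0(t_Q)$. By Remark~\ref{perturb} we can replace $F_Q$ by $P_Q$.

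This covers $\theta=0$. We now use induction on $\theta$ and assume $i<M$.

\emph{Step 1. Parameters.} We choose integers
\[
N\ll N_0\ll N_1\ll\dots\ll N_5\ll N^*,
\]
each large in terms of its predecessor, $\theta$ and absolute constants only. In particular $N_2\ge N^*(\theta-1,N_1)$ and $N^*\ge N^*(\theta-1,N_5)$, and Lemma~\ref{flat} is to hold with $N'=N_5$. The number $N_0$ is specified in Step 5, and all other requirements come from Lemmas~\ref{helly} and \ref{flat}(ii).

Let $\mathbb S$ be the compact set of homogeneous $h'\in K$ of degree $i$ with $|\nabla^ih'|=1$. For each $h'\in\mathbb S$ the induction hypothesis, applied to the label $(h,h')$ and to $i,N_1,\Lambda$, supplies a number $\eps(h')$. Choose a finite $\mathbb S_0\subset\mathbb S$ such that every $h''\in\mathbb S$ satisfies $|\nabla^i(h''-h')|<\eps(h')/2$ for some $h'\in\mathbb S_0$. Let $\eta$ be a small absolute multiple of the least of the numbers $1$ and $\eps(h')$, $h'\in\mathbb S_0$.

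Unless they are called absolute, constants may depend on all the quantities chosen so far. They do not depend on $\eps$, which is chosen last.

\emph{Step 2. The cubes without freedom in degree $i$.} For $Q\in\TT$ put
\begin{align*}
A(Q)&=\sup\big\{|\nabla^iq(x_Q)|:\ q\in K\cap\sigma_{N_2}(Q),\ |q|_{Q,i+1}\le\eta\,t_Q^i|\nabla^iq(x_Q)|\big\},\\
r_0(Q)&=\inf\big\{\eta A(Q')+V_i(t_{Q'},t_Q):\ Q'\in\TT,\ Q'\subset Q\big\}.
\end{align*}
Both may be infinite. We claim that
\begin{equation}\label{R0}
|q|_{Q,i}\lesssim|q|_{Q,i+1}+t_Q^i\,r_0(Q),\qquad q\in K\cap\sigma_{N_3}(Q).
\end{equation}
Let $Q'\subset Q$ belong to $\TT$. Lemmas~\ref{flat} and \ref{helly}, applied to $\Sigma_Q(0,q)$, give $q'\in K\cap C\sigma_{N_2}(Q')$ such that $(q,q')$ is a field of norm $\lesssim1$ on $\{Q,Q'\}$. By the definition of $A$ and \eqref{down},
\[
|\nabla^iq'(x_{Q'})|\lesssim A(Q')+t_{Q'}^{-i}|q'|_{Q',i+1}\lesssim A(Q')+t_Q^{-i}|q|_{Q,i+1}+V_i(t_{Q'},t_Q).
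\]
The same bound then holds for $|\nabla^iq(x_{Q'})|$, and hence for $|\nabla^iq|$ on $Q$. This proves \eqref{R0}.

Let
\[
\TT'=\{Q\in\TT:\ r_0(Q)\le20\rho_i(t_Q)\}.
\]
If $Q\in\TT$, $Q\subset R\subset Q_0$ and $t_R\in S_{i+1}(t_Q)$, then Lemma~\ref{records}(i) shows that
\begin{equation}\label{up}
R\in\TT\qquad\text{and}\qquad r_0(R)\le r_0(Q)+5\rho_i(t_R).
\end{equation}
For $R\ne Q$ also $\rho_i(t_Q)\le2^{-1/2}\rho_i(t_R)$. As $20\cdot2^{-1/2}+5<20$, the family $\TT'$ is $(i+1)$-closed. By \eqref{R0}, it satisfies (A2) with $i+1$, $N_5$ and a larger $\Lambda$. The induction hypothesis yields polynomials $P'_Q\in P_0+K$, $Q\in\TT'$. Let $\Sigma'$ be the system $\Sigma_{Q_0}(f,P_0)$ with the further conditions
\[
F_Q=P'_Q\quad(Q\in\TT'),\qquad F_Q\in P_0+K\quad(Q\in\TT).
\]
By Lemmas~\ref{flat} and \ref{helly}, $\Sigma'$ has an $N_4$-extendable solution, with constant $\lesssim1$, on every set of at most $N_0$ cubes. For each $Q\in\TT$ we fix the value $P^*_Q$ of such a solution on $\{Q\}$.

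\emph{Step 3. The remaining freedom.} For subcubes $Q,Q'$ of $Q_0$ let
\[
\delta(Q,Q')=V_i\big(\min\{t_Q,t_{Q'}\},\,t(Q,Q')\big),
\]
where $t(Q,Q')$ is the least side of a subcube of $Q_0$ containing both. We have $t(Q,Q'')\le2\max\{t(Q,Q'),t(Q',Q'')\}$, so $\delta$ satisfies the triangle inequality up to an absolute factor $C_0\geq 1$. For $Q\in\TT$ put
\[
r(Q)=\min\Big\{\delta(Q,Q_0),\ \inf_{Q'\in\TT}\big(\eta A(Q')+\delta(Q,Q')\big)\Big\}.
\]
Then $\rho_i(t_Q)\le r(Q)<\infty$, and
\begin{equation}\label{lip}
r(Q)\le C_0\big(r(Q')+\delta(Q,Q')\big).
\end{equation}
We claim that any two $N_4$-extendable solutions $F,\tilde F$ of $\Sigma'$ with constants $\lesssim1$ satisfy
\begin{equation}\label{rigid}
|F_Q-\tilde F_Q|_Q\lesssim t_Q^i\,r(Q),\qquad Q\in\TT .
\end{equation}

We first show that every $R\in\TT$ lies in some $R'\in\TT'\cup\{Q_0\}$ with
\begin{equation}\label{slow}
t_R\,V_{i+1}(t_R,t_{R'})\lesssim r_0(R).
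\end{equation}
Join $R$ to $Q_0$ by an increasing chain with one cube of each level, and let $R'$ be its first member in $\TT'\cup\{Q_0\}$. If $R'=R$, then \eqref{slow} holds because $r_0(R)\ge\rho_i(t_R)$. Otherwise let $u\in[t_R,t_{R'})$, and let $u^*$ be a maximum point of $\rho_{i+1/2}$ on $[t_R,u]$. Then $u^*\in S_{i+1}(t_R)$. By \eqref{up} the member of side $u^*$ belongs to $\TT\setminus\TT'$, and $15\rho_i(u^*)\le r_0(R)$. Hence
\[
\rho_{i+1}(u)\le u^{-1/2}\rho_{i+1/2}(u^*)\le r_0(R)(t_Ru)^{-1/2},
\]
and summation gives \eqref{slow}.

If $r(Q)=\delta(Q,Q_0)$, put $R=Q_0$. Otherwise choose $Q'\in\TT$ with $\eta A(Q')+\delta(Q,Q')\le2r(Q)$. Let $R\subset Q_0$ contain $Q\cup Q'$ and have as its side the least element of $S_i(t_{Q'})\cup\{t_0\}$ which is at least $t(Q,Q')$. By Lemma~\ref{records}(ii), $V_i(t_Q,t_R)\lesssim r(Q)$. Moreover either $R=Q_0$, or $R\in\TT$ and $r_0(R)\lesssim r(Q)$. Take $R'=Q_0$ in the first case, and $R'$ from \eqref{slow} in the second.

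By Lemma~\ref{helly}, the values $F_Q$ and $\tilde F_Q$ extend to $N_3$-extendable solutions of $\Sigma'$ on $\{Q,R,R'\}$. Their difference $G$ has $G_{R'}=0$. If $R\ne Q_0$, then \eqref{down} and \eqref{slow} give $|G_R|_{R,i+1}\lesssim t_R^ir(Q)$, and \eqref{R0} gives $|G_R|_{R,i}\lesssim t_R^ir(Q)$. The latter is trivial for $R=Q_0$. Now \eqref{down} yields $|G_Q|_{Q,i}\lesssim t_Q^ir(Q)$, and \eqref{rigid} follows from (A2).

\emph{Step 4. Blocks.} The constants $c_1,c_2,C_1,C_2$ below are absolute. Let $a=2^l$, $l\in\mathbb Z$. Call $t\in[t_1,t_0]$ \emph{$a$-small} if $\rho_i(t)\le c_1a$. Let $X_a$ be a maximal set of $a$-small levels with $V_i(\tau,\tau')>a$ for $\tau\ne\tau'$. For $\tau\in X_a$ define
\[
\zeta_{a,\tau}(t)=\min\big\{1,\ (2-V_i(t,\tau)/a)_+\big\},\qquad t\in[t_1,t_0].
\]
If $c_1\le\frac12$, then at every $a$-small level one of these functions equals $1$. If $c_1$ is small enough, Lemma~\ref{weights}(iv) shows that $\sum_{u\in J\cap(\tau,\tau')}\rho_i(u)$ is at least an absolute multiple of $a$ for $\tau<\tau'$ in $X_a$. So, for fixed $a$ and $t$, the number of $\tau$ with $\zeta_{a,\tau}(t)\ne0$ is absolutely bounded.

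The levels where $\zeta_{a,\tau}\ne0$ form an interval $[t^-,t^+]$ with $V_i(t^-,t^+)\le4a$. Let $t^*$ be the least element of $S_i(t^-)\cap[16t^+,t_0]$, or $t^*=t_0$ if this set is empty. By Lemmas~\ref{weights}(i) and \ref{records}(ii),
\begin{equation}\label{length}
V_i(t^-,t^*)\le C_1a .
\end{equation}
If $t^*<t_0$, divide $Q_0$ into cubes $U$ of side $t^*/8$. For each $U$ take a standard bump function $\psi$ which equals $1$ on $2U$ and is supported in $3U$, and a cube $R\subset Q_0$ of side $t^*$ containing $8U\cap Q_0$.

Put $c_2=(4C_0C_1)^{-1}$, and for $Q\in\TT$ let $a(Q)$ be the power of $2$ with $a(Q)\le c_2r(Q)<2a(Q)$. We say that $w=(a,\tau,U)$ \emph{covers} $Q\in\TT$ if
\[
a=a(Q),\qquad\zeta_{a,\tau}(t_Q)=1,\qquad Q\subset2U .
\]
A triple which covers some cube is a \emph{block}. We attach the index $w$ to its data, and put
\[
\TT_w=\{Q\in\TT:\ Q\subset R_w,\ t_Q\ge t_w^-\}.
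\]

Suppose that $t_Q$ is $a(Q)$-small, and choose $\tau$ with $\zeta_{a(Q),\tau}(t_Q)=1$. Then $t^*<t_0$, since otherwise \eqref{length} would give $r(Q)\le C_1a(Q)<r(Q)$. As $t_Q\le t^*/16$, the cube $Q$ is covered. Therefore
\begin{equation}\label{uncovered}
r(Q)\lesssim\rho_i(t_Q)\qquad\text{if } Q\in\TT\text{ is not covered}.
\end{equation}

If $w$ covers $Q$, then $t_w^*\in S_i(t_Q)$, and so $R_w\in\TT$. Any two cubes of $\TT_w$ have $\delta$-distance at most $C_1a_w$. By \eqref{lip} and the choice of $c_2$,
\begin{equation}\label{compare}
3C_1a_w\le r(Q')\le C_2a_w,\qquad Q'\in\TT_w .
\end{equation}
Call $w$ \emph{active} at $Q\in\TT$ if $\zeta_w(t_Q)\ne0$ and $Q$ meets $\supp\psi_w$. Then $Q\in\TT_w$. By \eqref{compare} only boundedly many values of $a_w$ can occur, so the number of blocks active at $Q$ is absolutely bounded.

We now enlarge the label in each block. By \eqref{compare}, $\eta A(R_w)\ge2C_1a_w$. Hence there is $q\in K\cap\sigma_{N_2}(R_w)$ such that $\lambda=|\nabla^iq(x_{R_w})|$ satisfies
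\[
V_i(t_w^-,t_w^*)\le\eta\lambda,\qquad|q|_{R_w,i+1}\le\eta\lambda\,(t_w^*)^i .
\]
The homogeneous part of degree $i$ of $\lambda^{-1}q(x_{R_w}+\cdot)$ belongs to $\mathbb S$. By Step 1 there is $h'\in\mathbb S_0$ such that $q$, $\lambda$ and $h'$ satisfy \eqref{lead} for $R_w$, $t_w^-$ and $\eps(h')$. For small $\eps$, Lemma~\ref{flat}(i) supplies the rest of (A1) for the label $(h,h')$. The family $\TT_w$ is $i$-closed in $R_w$. It inherits (A2) with the same $\Lambda$, because $\deg h'=i$ and the new $K$ is smaller.

We apply the induction hypothesis to $\Sigma_{R_w}(f,P^*_{R_w})$, after dividing by a constant. It gives $P^w_Q\in P_0+K$, $Q\in\TT_w$, such that this system with these prescribed values is $(N_1,C)$-solvable. Let $\Sigma^w$ be obtained by requiring in addition $F_Q\in P_0+K$ for all $Q\in\TT$, $Q\subset R_w$. By Lemmas~\ref{flat} and \ref{helly}, $\Sigma^w$ has an $N$-extendable solution, with constant $\lesssim1$, on every set of at most $N_0$ cubes.

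\emph{Step 5. Gluing.} Order the blocks linearly. For $Q\in\TT$ define $\bar P_Q$ as follows. Start with $P=P^*_Q$, run through the blocks $w$ active at $Q$ in increasing order, and each time replace $P$ by
\begin{equation}\label{recursion}
P+\zeta_w(t_Q)\,T_Q\big(\psi_w(P^w_Q-P)\big).
\end{equation}
We claim that $\Sigma_{Q_0}(f,P_0)$ with the values $\bar P_Q$ prescribed on $\TT$ is $(3N,C)$-solvable.

Let $\#Z\le3N$, and let $w_1<\dots<w_l$ be the blocks active at some cube of $Z\cap\TT$. Then $l$ is at most an absolute multiple of $N$. Put $Z_l=Z$, and let $Z_{j-1}$ be the enlargement of $Z_j$ given by Proposition~\ref{cutoff} for the block $w_j$. Thus $\#Z_0$ is bounded in terms of $N$ and absolute constants, and we let $N_0$ be such a bound.

Let $F$ be an $N_4$-extendable solution of $\Sigma'$ on $Z_0$. For $w=w_j$ let $F^w$ be an $N$-extendable solution of $\Sigma^w$ on the cubes of $Z_0$ in $R_w$. By \eqref{rigid} and \eqref{compare}, $|F^w_{R_w}-F_{R_w}|_{R_w}\lesssim(t_w^*)^ia_w$. Then \eqref{down} and (A2) show that $F^w-F$ satisfies \eqref{size} for $R_w$ and $a_w$, up to a constant.

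Starting from $F^{(0)}=F$, we construct solutions $F^{(j)}$ of $\Sigma_{Q_0}(f,P_0)$ on $Z_j$ with $\|F^{(j)}\|\lesssim1$ and
\begin{equation}\label{invariant}
|F^{(j)}_Q-F_Q|_Q\lesssim t_Q^i\,r(Q),\qquad Q\in Z_j\cap\TT .
\end{equation}
Let $w=w_j$. For $Q\in\TT$, $Q\subset R_w$, we have $r(Q)\lesssim a_w+V_i(t_Q,t_w^*)$ by \eqref{lip} and \eqref{compare}. So $G=F^w-F^{(j-1)}$ also satisfies \eqref{size} up to a constant. Put $F^{(j)}=F^{(j-1)}+\tilde G$, with $\tilde G$ from Proposition~\ref{cutoff}. On $\TT$ this changes only cubes at which $w$ is active, and there $|\tilde G_Q|_Q\lesssim t_Q^ia_w\lesssim t_Q^ir(Q)$. Hence \eqref{invariant} persists.

For $Q\in Z\cap\TT$, the polynomial $F^{(l)}_Q$ results from the recursion \eqref{recursion} started at $F_Q$ instead of $P^*_Q$. A block covering $Q$ replaces any $P$ by $P^w_Q$. Thus $F^{(l)}_Q=\bar P_Q$ if $Q$ is covered. Otherwise \eqref{rigid} and \eqref{uncovered} give $|F^{(l)}_Q-\bar P_Q|_Q\lesssim\rho_0(t_Q)$. Since $\bar P_Q(x_Q)=f(x_Q)$ whenever $x_Q\in E$, Remark~\ref{perturb} allows us to replace $F^{(l)}_Q$ by $\bar P_Q$. The claim is proved.

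\emph{Step 6. Return to $P_0+K$.} Because of the factors $\psi_w$, the polynomial $\bar P_Q$ need not lie in $P_0+K$. To correct this, apply Steps 2--5 also to each pair $(0,q_\nu)$ in place of $(f,P_0)$, as (A1) permits. Call the resulting polynomials $Y_{\nu,Q}$.

In this case the polynomials $P^*_Q$ and $P^w_Q$ entering \eqref{recursion} lie in $C\sigma_N(Q)$ and in $q_\nu+K\subset K_{\nu-1}$. By \eqref{down} and \eqref{lead} their seminorms $|\cdot|_{Q,d_\nu}$ are $\lesssim\lambda_\nu t_Q^{d_\nu}$, and by (A2) so are their norms $|\cdot|_Q$. Hence
\[
|Y_{\nu,Q}|_Q\lesssim\lambda_\nu t_Q^{d_\nu},\qquad Q\in\TT .
\]
Let $\#Z\le N$, and take $Z'$ from Proposition~\ref{division}. By Step 5 there are solutions $F$ and $y_\nu$ on $Z'$, with norms $\lesssim1$, whose values on $\TT$ are $\bar P_Q$ and $Y_{\nu,Q}$. None of these constants depends on $\eps$, so Proposition~\ref{division} applies when $\eps$ is small. The polynomial $\tilde F_Q$ in \eqref{proj} is determined by $P_0$, $\bar P_Q$ and the $Y_{\nu,Q}$. It is therefore independent of $Z$, and we take it as $P_Q$.
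\end{proof}

\subsection{Finiteness results}

\begin{theorem}\label{main}
Let $k\in\N_0$ and $m,n\in\N$. There are $N\in\N$ and $C>0$, depending only on $k,m,n$, with the following property. Let $\omega$ be a majorant, $E\subset\rn$ and $f:E\to\R$. Suppose that for every $S\subset E$ with $\#S\le N$ there is $F_S\in\CL(\rn)$ with
\[
F_S|_S=f|_S\qquad\text{and}\qquad\|F_S\,|\,\CL\|\le1 .
\]
Then there is $F\in\CL(\rn)$ with $F|_E=f$ and $\|F\,|\,\CL\|\le C$.
\end{theorem}

\begin{proof}
Let $N^*=N^*(D+M,2)$ and $N=(D+1)N^*+1$. Fix a unit cube $Q_0$. For each set $Z$ of at most $N^*$ subcubes consider those $P$ with $|P|_{Q_0}\le C$ for which $\Sigma_{Q_0}(f,P)$ has a solution on $Z$ of norm at most $C$. These sets are compact and convex. By the hypothesis and Proposition~\ref{dictionary}(i), any $D+1$ of them intersect if $C$ is a large absolute constant. Helly's theorem gives $P_0$ with $|P_0|_{Q_0}\le C$ such that $\Sigma_{Q_0}(f,P_0)$ is $(N^*,C)$-solvable.

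Take the empty label, $i=0$ and $\Lambda=1$, and let $\TT$ consist of all subcubes of $Q_0$ of side at least $t_1$. Then (A1) is void, (A2) is trivial, and $\TT$ is $0$-closed. Proposition~\ref{select} yields a field $(P_Q)_{Q\in\TT}$ which interpolates $f$. Its norm involves only two cubes at a time, and is therefore bounded by an absolute constant.

Let $\chi$ be as in Proposition~\ref{dictionary}(ii), and let $t_1\to0$. By the Arzel\`a--Ascoli theorem a subsequence of the resulting functions converges in $C^k(\rn)$. The limit is supported in $\supp\chi$, equals $\chi f$ on $E$, and has absolutely bounded norm. It remains to sum over a smooth partition of unity formed by lattice translates of one such $\chi$.
\end{proof}

In view of Example~\ref{ex} we obtain the following. For non-integer $s$ it is Fefferman's theorem, and for $s=1$ it is Shvartsman's.

\begin{corollary}
The finiteness principle \eqref{FP} holds in $B^s_{\infty,\infty}(\rn)$ for all $s>0$ and $n\in\N$.
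\end{corollary}

Linear extension operators were constructed in \cite{BS2} for $k=0$, $m=2$, and in \cite{Fe3} for $m=1$. Our proof gives them for the whole scale.

\begin{corollary}
For fixed $\omega$ and $E$, the extension $F$ can be chosen to depend linearly on $f\in\CL(E)$, and the resulting operator has norm at most $C(k,m,n)$.
\end{corollary}

\begin{proof}
We check by induction that in Proposition~\ref{select} the $P_Q$ can be taken linear in $(f,P_0)$, with a bound proportional to the solvability constant. The family $\TT'$, the blocks, their labels and the $Y_{\nu,Q}$ do not depend on $(f,P_0)$, and the operations \eqref{recursion} and \eqref{proj} are linear.

Only the choice of $P^*_Q$ remains. Let $p(f,P_0,P)$ be the least constant with which $P$ is the value of an $N_4$-extendable solution of $\Sigma'$ on $\{Q\}$. This is a seminorm on the vector space where it is finite. The triples with $(f,P_0)=0$ form a subspace $W$ of dimension at most $D$. By Auerbach's lemma and the Hahn--Banach theorem there is a projection $\Pi$ onto $W$ with $p\circ\Pi\le Dp$. For $v=(f,P_0,P)$, the element $v-\Pi v$ depends only on $(f,P_0)$, does so linearly, and minimises $p$ on $v+W$ up to the factor $1+D$. Take its last component as $P^*_Q$.

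The same argument applies to $P_Q$ in the case $i=M$, and to $P_0$ in the proof of Theorem~\ref{main}. Finally, take the limit $t_1\to0$ along a fixed free ultrafilter.
\end{proof}

\begin{remark}
The number $N$ produced by the induction is very large, and $C$ comes from a compactness argument. We do not determine the least possible $N$.
\end{remark}

\end{document}
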